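# A MINIMAL PRESENTATION OF EXTENDED 3-DIMENSIONAL BORDISM

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tortile object in a symmetric monoidal bicategory is a rigid balanced monoidal object satisfying the ribbon condition. We prove that the oriented bordism bicategory of 1-, 2- and 3-manifolds is obtained from the free symmetric monoidal bicategory on a tortile object by adjoining two 2-morphisms and three relations, and that neither number can be lowered. We deduce that the anomaly-free modular presentation of Bartlett, Douglas, Schommer-Pries and Vicary presents this bicategory once a second hexagon is added, and we show that this addition is necessary.

## 1. Introduction

Write $\mathbf{Bord}$ for the oriented bordism bicategory in dimensions 1, 2 and 3. It is symmetric monoidal under disjoint union, and it has:

- closed oriented 1-manifolds as objects;
- compact oriented surfaces between them as 1-morphisms;
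- compact oriented 3-dimensional bordisms with corners, up to diffeomorphism rel boundary, as 2-morphisms.

For a presentation $\mathcal P$, let $\mathbf F(\mathcal P)$ be the symmetric monoidal bicategory that it presents.

Bartlett, Douglas, Schommer-Pries and Vicary [2] reduced a presentation $\mathcal F$ with 132 relations to the *anomaly-free modular presentation* $\mathcal O$ with 33. The claim that these present $\mathbf{Bord}$ was left to a companion paper on higher Cerf theory. According to Lim's account of August 2026 [14, §1.2], Haïoun [8] and Sytilidis have since done much of that Cerf theory, and Bartlett, Douglas and Sytilidis have announced its completion. Lim proves that the realization functor $\mathbf F(\mathcal O)\to\mathbf{Bord}$ is full, and classifies the linear representations of $\mathbf{Bord}$ without using faithfulness. Faithfulness is what is needed for arbitrary targets, and linear representations cannot detect it [2, §5.5].

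We give a direct proof, for a smaller presentation. Let $\mathcal T$ be the presentation of a tortile object (Definition 4). Adjoining two generating 2-morphisms and three relations gives a presentation $\mathcal K_{\min}$ with 25 relations in all (Definition 7).

**Theorem 1.** *Geometric realization is a symmetric monoidal equivalence $\mathbf F(\mathcal K_{\min})\simeq\mathbf{Bord}$.*

Relative to the tortile object, this is the best possible.

**Theorem 2.** *Let $\mathcal P$ be obtained from $\mathcal T$ by adjoining $p$ generating 2-morphisms and $q$ relations. If the realization of $\mathcal T$ extends to an equivalence $\mathbf F(\mathcal P)\simeq\mathbf{Bord}$, then $p\ge2$ and $q\ge p+1$.*

We make no claim that the 22 relations of $\mathcal T$ are themselves minimal.

The presentation $\mathcal O$ lists only one of the two hexagon axioms for a braiding, on the grounds that the twist makes the other redundant [2, Definition 3]. This is not so. Let $\mathcal O^+$ be $\mathcal O$ with the second hexagon added.

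**Theorem 3.** *Geometric realization is a symmetric monoidal equivalence $\mathbf F(\mathcal O^+)\simeq\mathbf{Bord}$. On $\mathbf F(\mathcal O)$ it is not faithful.*

The proof carries out the Kirby calculus [7, 12, 16] inside the presented bicategory. We use the internal string diagrams of [3], which were available there only in linear representations. Our main new step is to make them available, with no loss of information, in an arbitrary symmetric monoidal bicategory. We do this by constructing a ribbon category with a "generic" object, whose closed loops behave as surgery curves.

The duality of this object is modelled on the dualizations of Day, McCrudden and Street [5]. Our bridges, and the use of cancellation to produce handle slides, follow Kerler's bridged links [10]. For connected surfaces, see the tangle presentations of [11] and the Hopf algebra presentation of [4].

1.1. **Outline.** Section 2 defines the presentations and their realization. Section 3 constructs the generic object. Section 4 develops the diagram calculus, and Section 5 derives the Kirby moves in it. Section 6 proves the equivalences in Theorems 1 and 3. Section 7 proves the second part of Theorem 3 and Theorem 2.

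## 2. The Kirby presentation

Presentations are understood as in [18] and [2, Appendix C]. Thus $\mathbf F(\mathcal P)$ is a quasistrict symmetric monoidal 2-category, and a symmetric monoidal functor out of it is specified by images of the generators satisfying the relations.

We write $I$ for the unit object, $\gamma$ for the symmetry, and $1$ for the identity of the generating object $X$. Juxtaposition is composition of 1-morphisms or whiskering, and $\circ$ is vertical composition. Interchangors are suppressed, as is whiskering in labels of arrows. We call 1-morphisms *words*, and words $I\to I$ *closed*.

2.1. **Tortile objects.**

**Definition 4.** The *tortile presentation* $\mathcal T$ has the following generators.

- An object $X$.
- 1-morphisms $m\colon X\otimes X\to X$, $d\colon X\to X\otimes X$, $u\colon I\to X$ and $c\colon X\to I$. We put $e=cm$ and $n=du$.
- The following 2-morphisms, together with inverses:
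$$\alpha\colon m(m\otimes1)\Rightarrow m(1\otimes m),\quad \lambda\colon m(u\otimes1)\Rightarrow1,\quad \rho\colon m(1\otimes u)\Rightarrow1,\quad \beta\colon m\Rightarrow m\gamma,\quad \theta\colon1\Rightarrow1.$$
- 2-morphisms $\eta\colon1\otimes1\Rightarrow dm$, $\epsilon\colon md\Rightarrow1$, $\nu\colon\mathrm{id}_I\Rightarrow cu$ and $\mu\colon uc\Rightarrow1$.
- A 2-morphism $\phi^{-1}\colon dm\Rightarrow(m\otimes1)(1\otimes d)$.

Its 22 relations are as follows.

- (Inverses) The ten equations for the five invertible generators.
- (Balanced) The pentagon, the triangle, both hexagons, and $\theta m=\beta\gamma\circ\beta\circ m(\theta\otimes\theta)$.
- (Adjoint) The four equations making $(\eta,\epsilon)$ and $(\nu,\mu)$ into adjunctions $m\dashv d$ and $u\dashv c$.
- (Rigidity) The two equations making $\phi^{-1}$ inverse to the Frobeniusator
$$\phi\colon\ (m\otimes1)(1\otimes d)\xrightarrow{\eta}dm(m\otimes1)(1\otimes d)\xrightarrow{\alpha}dm(1\otimes md)\xrightarrow{\epsilon}dm .$$
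- (Ribbon) $e(\theta\otimes1)=e(1\otimes\theta)$.

We call composites of these generators *tortile 2-morphisms*. Let $\phi'\colon(1\otimes m)(d\otimes1)\Rightarrow dm$ be the other Frobeniusator, built in the same way from $\alpha^{-1}$. Let $\check\rho\colon(1\otimes c)d\Rightarrow1$ and $\check\lambda\colon(c\otimes1)d\Rightarrow1$ be the mates of $\rho^{-1}$ and $\lambda^{-1}$. They compare right adjoints of isomorphic 1-morphisms, so they are invertible. Define the *cusp*
$$\zeta\colon\ (1\otimes e)(n\otimes1)\xrightarrow{\rho^{-1}}m(1\otimes ucm)(n\otimes1)\xrightarrow{\mu}m(1\otimes m)(n\otimes1)\xrightarrow{\alpha^{-1}}m(mdu\otimes1)\xrightarrow{\epsilon}m(u\otimes 1)\xrightarrow{\lambda}1,$$
and let $\zeta'\colon(e\otimes1)(1\otimes n)\Rightarrow1$ be its mirror image.

**Lemma 5.** *In $\mathbf F(\mathcal T)$ we have $\theta u=\mathrm{id}$, $\theta\circ\mu=\mu$ and $c\theta=\mathrm{id}$. The 2-morphisms $\phi'$, $\zeta$ and $\zeta'$ are invertible. In particular $X$ is self-dual.*

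*Proof.* Braiding with the unit is trivial, so the balancing equation on $u\otimes u$ says that $\theta u$ is idempotent. It is invertible, hence the identity. Then $\theta\circ\mu=\mu\circ\theta uc=\mu$. Therefore $\mu\circ uc\theta=\mu$, which gives $c\theta=\mathrm{id}$ by adjunction.

By the hexagons, $\beta$ is an isomorphism from the monoidal object $(X,m)$ to its reverse $(X,m\gamma)$. So $\beta$ and its mate conjugate $\phi$ into the Frobeniusator of the reverse, which is $\phi'$ up to symmetries.

The adjunction equations give $\epsilon\circ\alpha^{-1}=\epsilon m\circ m\phi'$. Substituting this shows that $\zeta$ is $\phi'$ followed by $\check\rho$ and $\lambda$. Likewise $\zeta'$ is $\phi$ followed by $\check\lambda$ and $\rho$. □

2.2. **The remaining handles.** Suppose we are given 2-morphisms
$$\Lambda\colon u\Rightarrow mdu,\qquad \mu^\dagger\colon1\Rightarrow uc,\qquad \nu^\dagger\colon cu\Rightarrow\mathrm{id}_I .$$
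Define
$$\epsilon^\dagger\colon\ 1\xrightarrow{\rho^{-1}}m(1\otimes u)\xrightarrow{\Lambda}m(1\otimes mdu)\xrightarrow{\alpha^{-1}}m(m\otimes1)(1\otimes du)\xrightarrow{\phi}mdm(1\otimes u)\xrightarrow{\rho}md. \tag{1}$$
For $f,f'\colon1\Rightarrow1$ put $[f,f']=\epsilon\circ m(f\otimes f')d\circ\epsilon^\dagger$. Put also
$$\chi=\mu\circ\mu^\dagger\colon1\Rightarrow1,\qquad \pi=\epsilon u\circ m(\theta\otimes1)du\colon mdu\Rightarrow u .$$

**Definition 6.** The *Kirby presentation* $\mathcal K$ is $\mathcal T$ with the further generators $\Lambda,\mu^\dagger,\nu^\dagger$ and four further relations:

- (Counit) $\nu^\dagger c\circ c\mu^\dagger=\mathrm{id}_c$.
- (Pivotality) $[\chi,\mathrm{id}]=\mathrm{id}$.
- (Modularity) $[\theta,\theta^{-1}]=\chi$.
- (Anomaly-freeness) $\pi\circ\Lambda=\mathrm{id}_u$.

**Definition 7.** The *minimal presentation* $\mathcal K_{\min}$ is $\mathcal T$ with two further generators, $\kappa\colon1\Rightarrow mduc$ and $\nu^\dagger$. Its three further relations are Counit, Pivotality and Modularity, where now
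$$\mu^\dagger:=\pi c\circ\kappa,\qquad \Lambda:=mdu\,\nu^\dagger\circ\kappa u . \tag{2}$$

We work with $\mathcal K$, and show in Section 6.4 that $\mathbf F(\mathcal K_{\min})\cong\mathbf F(\mathcal K)$.

2.3. **Comparison with the modular presentation.** The generators of $\mathcal O$ are those of $\mathcal T$ other than $\phi^{-1}$, together with $\eta^\dagger,\epsilon^\dagger,\mu^\dagger,\nu^\dagger$, which are the reverses of $\eta,\epsilon,\mu,\nu$. Its relations are:

- the Inverses, Balanced, Adjoint and Ribbon relations, with one hexagon omitted, and $\theta u=\mathrm{id}$;
- the equations making $(\epsilon^\dagger,\eta^\dagger)$ and $(\mu^\dagger,\nu^\dagger)$ into adjunctions $d\dashv m$ and $c\dashv u$;
- the equations making $\phi$ and $\phi'$ inverse to their daggers, where the dagger reverses a composite and replaces each generator by its reverse or inverse;
- $c[\chi,\mathrm{id}]u=c[\mathrm{id},\chi]u=\mathrm{id}$, $\ [\theta,\theta^{-1}]=[\theta^{-1},\theta]=\chi$, and $c[\theta,\mathrm{id}]u=\mathrm{id}$.

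**Lemma 8.** *There is a symmetric monoidal functor $\mathbf F(\mathcal K)\to\mathbf F(\mathcal O^+)$ sending $\phi^{-1}$ to $\phi^\dagger$, sending $\Lambda$ to $\epsilon^\dagger u$, and fixing the other generators. It sends the composite (1) to the generator $\epsilon^\dagger$.*

*Proof.* In $\mathbf F(\mathcal O^+)$, expanding $\phi^\dagger$ and using an equation of the adjunction $d\dashv m$ gives
$$m\phi^{-1}\circ\epsilon^\dagger m=\alpha^{-1}\circ m(1\otimes\epsilon^\dagger).$$
Whiskering with $1\otimes u$ shows that (1) is $\epsilon^\dagger$; compare [2, Lemma 14].

Counit and Modularity are relations of $\mathcal O$. Pivotality, in the form $[\chi,\mathrm{id}]=\mathrm{id}$, is [2, Lemma 15], whose proof does not involve the braiding. Anomaly-freeness follows from $c[\theta,\mathrm{id}]u=\mathrm{id}$, because whiskering with $c$ is injective on endomorphisms of $u$, by the adjunction $u\dashv c$. □

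2.4. **Geometric realization.** Assign solid pairs of pants to $m$ and $d$, half-balls to $u$ and $c$, and solid cylinders to identities and symmetries. Gluing these along their end discs assigns to each word $S$ a possibly disconnected handlebody $H_S$. The part of its boundary outside the end discs is the surface $|S|$.

Each tortile generator $\tau\colon S\Rightarrow T$ determines an embedding $\iota_\tau\colon H_S\to H_T$ that is standard on the end discs.

- For $\alpha,\lambda,\rho$ it is the evident planar diffeomorphism.
- For $\beta$ and $\theta$ it is a half twist of the legs and a full twist of the cylinder. We choose orientations so that these induce positive crossings and positive twists on ribbons.
- For $\eta,\epsilon,\nu,\mu$ it is the evident planar inclusion. For example, $\iota_\epsilon$ fills in the hole of $H_{md}$.
- The resulting $\iota_\phi$ is isotopic to a diffeomorphism, and $\iota_{\phi^{-1}}$ is its inverse.

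Shrink the image of $\iota_\tau$ away from $|T|$, and let $|\tau|$ be the complementary bordism from $|S|$ to $|T|$. Daggered generators are realized by the time-reversed bordisms. This is the realization described in [2, §2]. The definitions give the following facts.

- **(G1)** $H_u\cup|\Lambda|$ is the solid torus in which the curve around the hole bounds a disc. That is, it is $H_{mdu}$ surgered along its core, with the planar framing.
- **(G2)** $|\mu^\dagger|$ attaches a 2-handle along a meridian, so that $H_1\cup|\mu^\dagger|=S^2\times[0,1]$.
- **(G3)** $|\nu^\dagger|$ attaches a 3-handle.

We recall why the relations of $\mathcal O^+$ hold in $\mathbf{Bord}$. The two sides of each relation of $\mathcal T$ induce isotopic embeddings. Time reversal gives the daggered adjunctions, and it inverts mapping cylinders such as $|\phi|$ and $|\phi'|$. Hence (1) holds. By (G1)–(G3), the remaining relations express three standard facts:

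- a surgery curve meeting a 2-sphere once cancels that sphere;
- 0-surgery on an unknot gives $S^1\times S^2$, with the spanning disc completed to a sphere;
- $(+1)$-surgery on an unknot gives $S^3$.

We thus have symmetric monoidal functors $\mathbf F(\mathcal K)\to\mathbf F(\mathcal O^+)\to\mathbf{Bord}$. We denote realization by $|-|$ throughout.

## 3. A generic object

In this section $\mathbf B$ is any quasistrict symmetric monoidal 2-category with a tortile object $X$ and a 2-morphism $\Lambda\colon u\Rightarrow mdu$.

Let $\mathbf D$ be the symmetric monoidal bicategory of signed finite sets, oriented 1-dimensional bordisms, and isotopy classes of diffeomorphisms rel boundary. The automorphisms of a bordism in $\mathbf D$ are just the permutations of its circles. We use the cobordism hypothesis in dimension one [1, 9, 15], applied to $\mathbf B$ with its noninvertible 2-morphisms discarded. It gives the following statement.

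> *For every dualizable object $X$ of $\mathbf B$ there is a symmetric monoidal functor $J\colon\mathbf D\to\mathbf B$ with $J(+)=X$.*

By Lemma 5 and uniqueness of duals, we may assume that $J(-)=X$, and that $J$ sends $\mathrm{cup}\colon\emptyset\to(+,-)$ to $n$ and $\mathrm{cap}\colon(-,+)\to\emptyset$ to $e$.

Let $E\colon\mathbf B\to\mathbf{Cat}$ be a lax symmetric monoidal 2-functor, with structure functors $\boxtimes\colon E(A)\times E(B)\to E(A\otimes B)$. We abbreviate $E(S)$ to $S$ and $E(\tau)$ to $\tau$. The category $\mathcal V=E(I)$ is symmetric monoidal. The category $\mathcal C=E(X)$ is balanced monoidal [6], with product $x\otimes y=m(x\boxtimes y)$ and unit $\mathbb 1=u(1_{\mathcal V})$.

**Proposition 9.** *There are such a functor $E$ and objects $V,V^*\in\mathcal C$ with the following properties.*

1. *For every $r\geq0$, a 2-morphism between 1-morphisms $X^{\otimes r}\to A$ is determined by its component at $V^{\boxtimes r}$.*
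2. *The object $V^*$ is dual to $V$, and the full subcategory $\mathcal C_0\subset\mathcal C$ on tensor words in $V$ and $V^*$ is a ribbon category.*
3. *Let $j\colon V\boxtimes V^*\to d\mathbb 1$ be adjunct to the evaluation $V\otimes V^*\to\mathbb 1$. Then the coevaluation $\mathbb 1\to V\otimes V^*$, followed by $m(j)$, equals $\Lambda\colon\mathbb 1\to md\mathbb 1$.*

*Proof.* We first construct a preliminary functor $E_0$. An object of $E_0(A)$ is a pair $(P,f)$, where $P$ is a signed set and $f\colon JP\to A$. A morphism $(P,f)\to(P',f')$ is a pair
$$(W\colon P'\to P,\ \ \sigma\colon f\,JW\Rightarrow f'),$$
taken up to diffeomorphism of $W$. Morphisms compose by pasting.

The 1- and 2-morphisms of $\mathbf B$ act by postcomposition. We put $(P,f)\boxtimes(Q,h)=(P\sqcup Q,f\otimes h)$. In other words, $E_0(A)$ is the homotopy category of the Grothendieck construction of $P\mapsto\mathbf B(JP,A)$. The functor $(P,A)\mapsto\mathbf B(JP,A)$ is lax symmetric monoidal, and hence so is $E_0$.

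Put $V=(+,1)$ and $V^*=(-,1)$, and define
$$\mathrm{ev}=(\mathrm{cup},\epsilon u)\colon V\otimes V^*\to\mathbb 1,\qquad \mathrm{coev}_0=(\mathrm{cap},\mu m)\colon\mathbb 1\to V^*\otimes V .$$
The two zigzag composites have intervals as their bordisms, and $\zeta,\zeta'$ as their 2-morphisms. So both are invertible by Lemma 5. It follows that $\mathrm{ev}$ is a duality pairing. Its coevaluation is $(\mathrm{id}\otimes z^{-1})\circ\mathrm{coev}_0$, where $z$ is the zigzag on $V$.

The Ribbon relation and interchange give $(\theta\otimes\mathrm{id})\circ\mathrm{coev}_0=(\mathrm{id}\otimes\theta)\circ\mathrm{coev}_0$. Since $\theta$ commutes with $z$, this says that $\theta_{V^*}=(\theta_V)^*$. Hence (2) holds in $E_0$.

The other coevaluation $\mathrm{coev}'\colon\mathbb 1\to V\otimes V^*$ is $\mathrm{coev}_0$ followed by $z^{-1}$, a braiding and a twist. Together these three form a morphism whose bordism is the transposition and whose 2-morphism is an isomorphism $m\gamma\Rightarrow m$. By interchange,
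$$\mathrm{coev}'=(\mathrm{cap}',\ \mu m\circ u\psi),$$
where $\mathrm{cap}'\colon(+,-)\to\emptyset$ is the other cap and $\psi\colon J(\mathrm{cap}')\Rightarrow e$ is invertible. Define
$$\omega=\psi^{-1}n\circ c\Lambda\circ\nu\colon\ \mathrm{id}_I\Rightarrow J(\mathrm{cap}')\,n\cong J(S^1).$$

Let $E(A)$ be the quotient of $E_0(A)$ by the identifications
$$(W\sqcup S^1,\sigma)\sim\big(W,\ \sigma\circ(\mathrm{id}\otimes\omega)\big).$$
The symmetric monoidal category $\mathbf B(I,I)$ acts on all hom-categories, compatibly with composition and tensor product. So these identifications are compatible with composition, with $\boxtimes$ and with postcomposition. Thus $E$ is lax symmetric monoidal and still satisfies (2).

The 2-morphism $\omega^{\otimes r}$ is invariant under permutations, and a bordism without circles has no automorphisms. Therefore the morphisms $(P,f)\to(P',f')$ of $E(A)$ form the set
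$$\coprod_W\mathrm{Hom}(f\,JW,f'),$$
where $W$ ranges over diffeomorphism classes of bordisms without circles. The component of $\tau$ at $V^{\boxtimes r}$ is $(\mathrm{id},\tau)$, which proves (1).

Finally $j=(\mathrm{cup},\mathrm{id}_n)$, so
$$m(j)\circ\mathrm{coev}'=(S^1,\ \mu mn\circ u\psi n)\sim(\emptyset,\ \mu mn\circ uc\Lambda\circ u\nu)=(\emptyset,\Lambda).$$
This proves (3). □

## 4. Internal string diagrams

We keep $\mathbf B$ and $E$ as above, and suppose in addition that we are given $\mu^\dagger$ and $\nu^\dagger$ satisfying the Counit relation. No other relation of Definition 6 is used in this section.

We use the Reshetikhin–Turaev theorem [19, Theorem I.2.5]: ribbon graphs in a solid cylinder, coloured by a ribbon category, evaluate to morphisms of that category, invariantly under isotopy and compatibly with composition and tensor product.

We also use the following general position principle. Suppose a 3-manifold is cut along a surface $F$. Then every isotopy of ribbon graphs is a sequence of isotopies away from $F$ and of moves pushing a graph in a collar $F\times[0,1]$ across $F$.

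4.1. **Sockets.** The category $\mathcal V$ acts on each $E(A)$ by $v\cdot x=v\boxtimes x$. All the functors $E(S)$ and transformations $E(\tau)$ respect this action. In particular $u(v)\cong v\cdot\mathbb 1$, so that $\mu$ and $\mu^\dagger$ have components
$$\mu_x\colon cx\cdot\mathbb 1\to x,\qquad \mu_x^\dagger\colon x\to cx\cdot\mathbb 1 .$$

We wish to treat $\mu_x$ as a coupon with no inputs. Given a finite indexed family $(v_i)$ of objects of $\mathcal V$, let $E^\flat(A)$ have the same objects as $E(A)$. A morphism $x\to y$ of $E^\flat(A)$ is a list of indices $i_1,\dots,i_r$ together with a morphism
$$(v_{i_1}\otimes\dots\otimes v_{i_r})\cdot x\to y$$
of $E(A)$, taken up to reordering of the list. Composition and $\boxtimes$ concatenate the lists.

Since $\mathcal V$ is symmetric and all the structure respects its action, $E^\flat$ is again a lax symmetric monoidal 2-functor. The full subcategory of $E^\flat(X)$ on the objects of $\mathcal C_0$ is again ribbon. If no index is repeated, reordering loses no information.

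By a *graph* we mean a ribbon graph whose strands are oriented and coloured by $V$, and whose coupons are all sockets. A *socket of type $x\in\mathcal C_0$* is a coupon with no inputs and with output $x$, coloured by $\mu_x$. We take one index for each socket, with $v_i=cx_i$.

4.2. **Graphs in handlebodies.** Let $\Gamma\subset H_S$ be a graph, with ends $a_1,a_2,\dots\in\mathcal C_0$ on the source discs and $b_1,b_2,\dots\in\mathcal C_0$ on the target discs. Its *value* is a morphism
$$\langle\Gamma\rangle\colon\ b_1\boxtimes b_2\boxtimes\cdots\ \longrightarrow\ S(a_1\boxtimes a_2\boxtimes\cdots)$$
in $E^\flat$, defined as follows.

- For $S=1$, $m$ and $u$, it is the Reshetikhin–Turaev value $b\to a$, $\ b\to a_1\otimes a_2$ and $b\to\mathbb 1$, respectively.
- For $S=d$ and $c$, it is the adjunct of the Reshetikhin–Turaev value $b_1\otimes b_2\to a$ and $\mathbb 1\to a$, respectively.
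- For tensor products and symmetries, we use the symmetric monoidal structure of $E^\flat$.
- For a composite $TS$, we put $\langle\Gamma\rangle=T\langle\Gamma\cap H_S\rangle\circ\langle\Gamma\cap H_T\rangle$.

**Lemma 10.**

1. *The value $\langle\Gamma\rangle$ depends only on the isotopy class of $\Gamma$.*
2. *For a tortile 2-morphism $\tau\colon S\Rightarrow T$ we have $\tau\circ\langle\Gamma\rangle=\langle\iota_\tau\Gamma\rangle$.*
3. *The core of $H_{mdu}$, with planar framing and oriented as $V$ in the left leg, has value $\Lambda$.*

*Proof.* (1) Isotopies within a piece are covered by the Reshetikhin–Turaev theorem. The value of each piece is natural in its ends, so pushing a graph across a gluing disc does not change the composite.

(2) By naturality and the monoidality of $E^\flat$, it suffices to treat an unwhiskered generator or an interchangor. For an interchangor, both sides are the $\boxtimes$-product of the values of the two pieces. The generators $\alpha,\lambda,\rho,\beta,\theta$ are the structure maps of the ribbon category, so the claim holds for them and their inverses.

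For $\eta$, a graph in $H_{1\otimes1}$ has value $f_1\boxtimes f_2$. Then $\eta\circ(f_1\boxtimes f_2)$ is the adjunct of $f_1\otimes f_2$, which is the value of the image graph in $H_{dm}$.

For $\epsilon$, a graph in $H_{md}$ consists of some $f\colon b\to z_1\otimes z_2$ and some $h\colon z_1\otimes z_2\to a$. Its value is $m(\bar h)\circ f$, where $\bar h$ is the adjunct of $h$. Composing with $\epsilon$ gives $h\circ f$, which is the value after the hole is filled.

The arguments for $\nu$ and $\mu$ are the same. The claim for $\phi^{-1}$ follows from the claim for $\phi$.

(3) This is Proposition 9(3). □

4.3. **Bridges.** For $x,y\in\mathcal C$ define
$$\delta_{x,y}\colon\ c(x\otimes y)\xrightarrow{c(\mu^\dagger_x\otimes\mathrm{id})}c(cx\cdot y)\cong cx\otimes cy .$$
This is natural and respects the $\mathcal V$-action in each variable. For $x\in\mathcal C_0$, let
$$w_x\colon1_{\mathcal V}\to cx\otimes cx^*$$
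be the adjunct of the coevaluation $\mathbb 1\to x\otimes x^*$, followed by $\delta_{x,x^*}$.

**Definition 11.** A *diagram* $D$ on a word $S$ is a graph in the disjoint union of $H_S$ and finitely many *extra balls* $H_{cu}$, whose sockets are matched in pairs of types $(x,x^*)$. These pairs are called *bridges*. The *value* $\langle D\rangle$ is obtained from the value of the graph by precomposing with $w_x$ for each bridge and postcomposing with $\nu^\dagger$ for each extra ball. It is a morphism in $E$.

A diagram also describes a manifold. Cap off each extra ball to a 3-sphere. For each bridge, remove small balls around its two sockets, and identify the boundary spheres by the reflection that matches the ends of the strands. This gives an oriented 3-manifold $N(D)$ containing a framed tangle. When $S$ is closed the tangle is a link, and we write $M(D)$ for the result of surgery on it. The boundary of $M(D)$ is $|S|$.

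**Lemma 12.**

1. *The value of a diagram does not depend on the order of the two sockets of a bridge.*
2. *The value is unchanged when a graph attached to one socket of a bridge is pushed across the bridge. This graph may contain sockets of other bridges.*
3. *The morphism $\mu_x^\dagger$ is the value of the diagram on $uc$ in which parallel strands $x$ pass from one half-ball to the other across a bridge.*
4. *An extra ball containing only a socket of type $\mathbb 1$ may be deleted, together with its bridge. Moreover $u\nu^\dagger\circ\mu^\dagger u=\mathrm{id}_u$, so that $c\dashv u$.*

*Proof.* (1) Define $\delta'_{x,y}$ like $\delta_{x,y}$, but by applying $\mu^\dagger$ to $y$. By the Counit relation, both $\delta$ and $\delta'$ equal the composite
$$c(x\otimes y)\xrightarrow{c(\mu_x^\dagger\otimes\mu_y^\dagger)}cx\otimes cy\otimes c\mathbb 1\xrightarrow{\nu^\dagger}cx\otimes cy .$$
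So $\delta=\delta'$. By naturality of the braiding, $\delta$ therefore carries the braiding of $\mathcal C$ to the symmetry of $\mathcal V$. The coevaluations of $x$ and $x^*$ differ by a braiding and a twist, and $c\theta=\mathrm{id}$. Hence $w_{x^*}$ is $w_x$ followed by the symmetry.

(2) Let the graph have value $f\colon x\to y$ in $E^\flat$. By naturality of $\mu$, a socket of type $x$ followed by $f$ equals a socket of type $y$ precomposed with $c(f)$. In the ribbon category we have
$$(f\otimes\mathrm{id})\circ\mathrm{coev}_x=(\mathrm{id}\otimes f^*)\circ\mathrm{coev}_y .$$
Applying $\delta$ gives $(cf\otimes\mathrm{id})\circ w_x=(\mathrm{id}\otimes cf^*)\circ w_y$. Here $f^*$ is the value of the rotated graph, which is what emerges from the other socket.

(3) Feeding $w_x$ into a socket of type $x^*$ gives $(\mu_x^\dagger\otimes\mathrm{id})\circ\mathrm{coev}_x\colon\mathbb 1\to cx\cdot x^*$. The socket of type $x$ in $H_c$ has value $\mathrm{id}_{cx}$. The value of the diagram is obtained by pairing $x^*$ with the incoming $x$, and this gives $\mu_x^\dagger$ by a zigzag identity.

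(4) The Counit relation says that $(\nu^\dagger\otimes\mathrm{id})\circ\delta'_{\mathbb 1,\mathbb 1}=\mathrm{id}$. Since $\delta'=\delta$, we get $c(u\nu^\dagger\circ\mu^\dagger u)=\mathrm{id}$, and hence $u\nu^\dagger\circ\mu^\dagger u=\mathrm{id}$. We also get $(\nu^\dagger\otimes\mathrm{id})\circ w_{\mathbb 1}=\nu$. Feeding $\nu$ into the remaining socket gives $\mathrm{id}_{\mathbb 1}$. □

**Corollary 13.** *Choose any subset of the bridges of $D$. Let $N'$ be the manifold formed as above, but using only these bridges. The strands and the remaining sockets form a graph in $N'$, and $\langle D\rangle$ depends only on its isotopy class.*

*Proof.* Apply general position to the spheres of the chosen bridges. A graph in $S^2\times[0,1]$ can be isotoped into $D^2\times[0,1]$, and an isotopy of graphs in $S^3$ can be made to miss a point. So Lemmas 10(1) and 12(2) cover all the moves required. □

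**Proposition 14.** *Let $\tau\colon S\Rightarrow T$ be a composite of generators of $\mathcal K$, and let $D$ be a diagram on $S$. There is a diagram $\tau D$ on $T$ with $\langle\tau D\rangle=\tau\circ\langle D\rangle$. If $S$ is closed, then $M(\tau D)\cong M(D)\cup|\tau|$ rel boundary.*

*Proof.* It suffices to treat a whiskered generator or an interchangor.

- If $\tau$ is tortile, apply $\iota_\tau$ to $D$.
- For $\Lambda$, isotope $D$ off $H_u$, replace $H_u$ by $H_{mdu}$, and add the core.
- For $\mu^\dagger$, make the strands parallel in the cylinder concerned, and replace that cylinder by the diagram of Lemma 12(3).
- For $\nu^\dagger$, regard the component $H_{cu}$ as an extra ball.

The claim about values follows from Lemmas 10 and 12(3). The claim about manifolds follows from the definition of $|\tau|$ and (G1)–(G3). □

## 5. The Kirby moves

From now on $\mathbf B=\mathbf F(\mathcal K)$. To put a bridge *across* a bundle of parallel strands means to cut the bundle and rejoin it through a bridge with adjacent sockets. By Lemmas 12(3) and 10(2), this represents $\chi$.

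5.1. **The relations as local moves.**

**Lemma 15.** *The following local moves, and their inverses, preserve the value of a diagram.*

- **(P)** *Beside a planar bundle of strands, add a small planar circle on the right, oriented as $V$ along the side next to the bundle. Then put one bridge across the bundle and that side of the circle.*
- **(M)** *Replace a bridge across a bundle by a 0-framed meridian of the bundle, oriented so as to link a strand $V$ positively.*
- **(A)** *Add a split $(+1)$-framed unknot.*

*Proof.* Apply Proposition 14 to parallel strands $x$ in a solid cylinder. By (1), $\epsilon^\dagger$ sends them along the left leg of $H_{md}$ and adds the core circle. Then $m(f\otimes f')d$ acts on the two legs, and $\epsilon$ fills in the hole. So Pivotality is (P).

In the same way, $[\theta,\theta^{-1}]_x$ is $\theta_x$ composed with a 0-framed meridian. Since $\theta\circ\chi=\chi$ by Lemma 5, Modularity gives (M). Finally $\pi\circ\Lambda$ is the value of the $(+1)$-framed unknot. □

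5.2. **Cancellation.**

**Lemma 16.** *Suppose a closed component $K$ of a diagram crosses some bridge exactly once. Delete $K$ and that bridge, and rejoin the other strands which crossed the bridge by running them parallel to $K$. This does not change the value.*

*Proof.* By Lemma 12(1), we may take the first socket of the bridge to be the one at which $K$ appears as $V$. By Lemma 12(2), we may push a braid across the bridge so that $K$ is the last strand there.

Let $N'$ be formed using all the other bridges. In $N'$, the two sockets and the ribbon $K$ joining them form an embedded disc. So there is an isotopy of $N'$ shrinking this disc into a small ball, in which the sockets, $K$ and the ends of the other strands have the standard position produced by (P). This isotopy preserves the value, by Corollary 13. Undo (P), and then undo the isotopy. The result is the diagram described. □

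5.3. **Moves on links.** We use the following theorem of Kirby, Fenn–Rourke and Roberts [7, 12], in the form given in [16, Theorem 1 and the discussion preceding it].

> *Let $N$ be a compact connected oriented 3-manifold. Every compact connected oriented 3-manifold whose boundary is identified with $\partial N$ is obtained, rel boundary, by surgery on a framed link in $N$. Two framed links give the same oriented manifold rel boundary if and only if they are related by isotopies and the following moves and their inverses:*
>
> - *(O1) adding a split $(\pm1)$-framed unknot;*
> - *(O2) sliding one component over another;*
> - *(O3) deleting a component together with a 0-framed meridian of it.*

**Lemma 17.** *Let $D$ be a diagram on a closed word. Its value does not depend on the orientation of the link in $N(D)$, and it is unchanged by (O1), (O2) and (O3).*

*Proof.* *Orientation.* Apply (P) to a single strand of a component $K$, introducing a bridge and a small circle $K'$. The component $K$ also crosses this bridge once, so we may cancel $K$ by Lemma 16. This reroutes $K'$ backwards along $K$. The result is the original diagram with $K$ reversed.

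*(O2).* To slide $K_1$ over $K_2$, isotope $K_1$ along the band until a strand of it lies immediately to the left of a strand of $K_2$. Apply (P) to these two strands, introducing a circle $K'$ on their right. Now cancel $K_2$. Then $K'$ becomes a copy of $K_2$ with the same framing, and $K_1$ becomes its band sum with a parallel copy of $K_2$. This is the handle slide.

*(O3).* By (M), replace the meridian by a bridge. The component crosses this bridge once and nothing else crosses it, so Lemma 16 deletes both.

*(O1).* The positive case is (A). To remove a split $(-1)$-framed unknot, add a split $(+1)$-framed unknot and slide it over the first. This produces a Hopf link with framings $-1$ and $0$, which (O3) deletes. □

**Proposition 18.** *Let $D$ and $D'$ be diagrams on a closed word $S$. If $M(D)\cong M(D')$ rel boundary, then $\langle D\rangle=\langle D'\rangle$.*

*Proof.* We first put $D$ in a standard form, by moves preserving both $\langle D\rangle$ and $M(D)$. Order the components of $H_S$ once and for all. Form a multigraph whose vertices are these components and the extra balls, and whose edges are the bridges. Its connected components correspond to those of $M(D)$. In each, choose a spanning tree. Root the tree at the first component of $H_S$ that occurs in it, or at an extra ball if none occurs. Now proceed as follows.

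1. Take the non-root vertices in order of decreasing distance from the root. At each, push all other sockets across the bridge leading towards the root, using Corollary 13. Afterwards every non-root vertex has one socket, whose partner is at the root.
2. For each non-root extra ball, push its whole contents across its bridge. Then delete it by Lemma 12(4).
3. For each bridge with both sockets at a root, bring the sockets together and apply (M). This preserves $M(D)$, since 0-surgery on an unknot gives $S^1\times S^2$.
4. Isotope the remaining sockets to positions fixed in advance.

Now $N(D)$ depends only on $M(D)$. It has one 3-sphere for each closed component of $M(D)$. For each other component of $M(D)$, it has the connected sum of the corresponding components of $H_S$.

Do the same for $D'$. After renumbering the extra balls, we have two framed links in one manifold, with diffeomorphic surgeries on each component. The theorem quoted above, Corollary 13 and Lemma 17 show that their values agree. □

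## 6. From the Kirby presentation to bordisms

6.1. **Reduction to closed surfaces.**

**Lemma 19.** *In $\mathbf F(\mathcal K)$, the 2-morphism $\epsilon^\dagger$ is the unit of an adjunction $d\dashv m$. Hence every word has a right adjoint.*

*Proof.* Define
$$\eta^\dagger\colon\ dm\xrightarrow{\phi^{-1}}(m\otimes1)(1\otimes d)\xrightarrow{\mu^\dagger}(m\otimes1)(1\otimes uc\otimes1)(1\otimes d)\xrightarrow{\rho,\ \check\lambda}1\otimes1 ,$$
and put $Z_m=m\eta^\dagger\circ\epsilon^\dagger m$ and $Z_d=\eta^\dagger d\circ d\epsilon^\dagger$.

On each of $m$ and $d$, take the planar diagram consisting of two strands $V$, one through each leg. Their values are $\mathrm{id}_{V\otimes V}$ and $\eta_{V\boxtimes V}$. Apply $Z_m$ and $Z_d$ to them as in Proposition 14.

In both cases $\epsilon^\dagger$ creates a hole and a circle $K$ around it. After $\phi^{-1}$, the cylinder on which $\mu^\dagger$ acts lies on the unique cycle of the handlebody. So $K$ crosses the new bridge once, and we cancel it by Lemma 16.

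All these operations are planar. The result therefore consists of two planar arcs with the original oriented ends, and so it is the original diagram. By Proposition 9(1), $Z_m=\mathrm{id}$ and $Z_dm\circ\eta=\eta$. The second equation gives $Z_d=\mathrm{id}$, by the adjunction $m\dashv d$.

Together with Lemma 12(4), this shows that all the generating 1-morphisms have right adjoints. □

Let $S,T\colon A\to B$ be words. Since $X$ is dualizable, they have transposes $\hat S,\hat T\colon I\to A^\vee\otimes B$. By Lemma 19,
$$\mathrm{Hom}(S,T)\cong\mathrm{Hom}(\hat S,\hat T)\cong\mathrm{Hom}(\mathrm{id}_I,\hat S^{R}\hat T),$$
where $\hat S^R$ is the right adjoint of $\hat S$. A symmetric monoidal functor respects these bijections. So to prove that realization is bijective on 2-morphisms, it suffices to consider $\mathrm{Hom}(\mathrm{id}_I,S)$ for closed words $S$.

6.2. **Faithfulness.** Let $\sigma\colon\mathrm{id}_I\Rightarrow S$. Applying Proposition 14 to the empty diagram gives a diagram $D$ such that $\langle D\rangle$ is the component of $\sigma$ at $1_{\mathcal V}$ and $M(D)\cong|\sigma|$. By Proposition 18, $|\sigma|$ determines $\langle D\rangle$. By Proposition 9(1), this determines $\sigma$.

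6.3. **Fullness.** For $\mathcal O$ this is recorded in [14]; we give a proof for $\mathcal K$.

Up to isomorphism of 1-morphisms, $X$ is a commutative Frobenius algebra. The 2-dimensional oriented bordism category is free on such an algebra [13]. Hence every surface bordism between unions of standard circles is realized by a word. Also every closed word is isomorphic to a product, in any order, of words $\Sigma_g=c(md)^gu$.

Let $M$ be a 3-manifold with boundary $|S|$. Treating its components separately, we may assume that $M$ is connected and $S=\Sigma_{g_1}\cdots\Sigma_{g_r}$. Put $S'=\Sigma_{g_1+\dots+g_r}$. Let $\tau\colon S'\Rightarrow S$ consist of $r-1$ copies of $\mu^\dagger$, or of $\nu^\dagger$ if $r=0$.

Then $M$ is obtained by surgery on a framed link $L$ in the connected manifold $H_{S'}\cup|\tau|$. By general position we may take $L\subset H_{S'}$. It remains to realize the surgery of $H_{S'}$ along $L$.

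Slice $H_{S'}$ into layers. Arrange that each layer contains either one generator of $S'$, with the strands passing straight through, or one minimum, maximum or crossing of $L$. Reading $L$ in the same way gives a closed word $S_L$ in $n$, $e$ and $\gamma$, whose handlebody is a tubular neighbourhood of $L$.

Let $m_k\colon X^{\otimes k}\to X$ be the iterated product, with $m_0=u$. At each level, let $m_\bullet$ be the tensor product of the $m_k$, where $k$ counts the strands through each disc. For corresponding layers $T_i$ of $S_L$ and $S_i$ of $S'$, there is a tortile 2-morphism $m_\bullet T_i\Rightarrow S_i\,m_\bullet$ whose embedding is the inclusion of the strands. Apart from associators and unitors, it is:

- the identity for $m$ and $u$;
- $\eta$ for $d$, and $\nu$ for $c$;
- $\epsilon$ for a minimum, $\mu$ for a maximum, and $\beta^{\pm1}$ for a crossing.

Pasting these gives $S_L\Rightarrow S'$, whose embedding takes the cores of $H_{S_L}$ to $L$.

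The cusps, $\beta$, its mate and the interchangors give an isomorphism $(cmdu)^{\otimes\ell}\cong S_L$, where $\ell$ is the number of components of $L$. Its embedding is isotopic to a diffeomorphism. On each factor, $c\Lambda\circ\nu$ realizes surgery along the core, and powers of $\theta$ adjust the framing. The composite $\mathrm{id}_I\Rightarrow S'$ realizes the required surgery.

6.4. **Proof of Theorem 1.** Realization $\mathbf F(\mathcal K)\to\mathbf{Bord}$ is essentially surjective on objects and on 1-morphisms, and it is bijective on 2-morphisms. It is therefore a symmetric monoidal equivalence [18].

It remains to identify $\mathbf F(\mathcal K_{\min})$ with $\mathbf F(\mathcal K)$. Lemma 12(4) uses only the Counit relation, so $u\nu^\dagger\circ\mu^\dagger u=\mathrm{id}$ holds in both.

In $\mathbf F(\mathcal K_{\min})$, the formulas (2) and interchange give
$$\pi\circ\Lambda=u\nu^\dagger\circ\mu^\dagger u=\mathrm{id},\qquad \Lambda c\circ\mu^\dagger=mdu\,(\nu^\dagger c\circ c\mu^\dagger)\circ\kappa=\kappa .$$
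In particular Anomaly-freeness holds there. In $\mathbf F(\mathcal K)$, put $\kappa=\Lambda c\circ\mu^\dagger$. Then
$$\pi c\circ\kappa=\mu^\dagger,\qquad mdu\,\nu^\dagger\circ\kappa u=\Lambda\circ u\nu^\dagger\circ\mu^\dagger u=\Lambda .$$
So the two substitutions define mutually inverse functors. □

6.5. **Proof of the first part of Theorem 3.** The functor $\mathbf F(\mathcal K)\to\mathbf F(\mathcal O^+)$ is the identity on objects and 1-morphisms. It is injective on 2-morphisms, because its composite with realization is.

By Lemma 8, its image contains every generator except possibly $\eta^\dagger$. The counit of an adjunction is determined by the unit, so the counit constructed in Lemma 19 maps to $\eta^\dagger$. Hence the functor is an isomorphism, and $\mathbf F(\mathcal O^+)\simeq\mathbf{Bord}$. □

## 7. The second hexagon and minimality

7.1. **A family of examples.** Let $A$ be a finite abelian group, and put $s=\sqrt{|A|}$. In the bicategory $2\mathbf{Vect}$ of finite semisimple $\mathbb C$-linear categories, let $X$ be the category of $A$-graded vector spaces. Let $m$ and $u$ be its usual product and unit, with trivial $\alpha,\lambda,\rho$. Their right adjoints are
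$$d(\mathbb C_g)=\bigoplus_h\mathbb C_h\boxtimes\mathbb C_{g-h},\qquad c(Y)=Y_0 .$$

In the evident bases, $\eta$ and $\mu$ are inclusions of summands, $\epsilon$ is summation, and $\nu$ is the identity. Using transposes in these bases, put
$$\eta^\dagger=s\,\eta^{\mathsf T},\qquad \mu^\dagger=s\,\mu^{\mathsf T},\qquad \epsilon^\dagger=s^{-1}\epsilon^{\mathsf T},\qquad \nu^\dagger=s^{-1}\nu^{\mathsf T}.$$
All the adjunction equations hold. The Frobeniusators are permutation matrices, and their daggers are their transposes, so they are inverse to their daggers.

Endomorphisms of the identity functor are functions on $A$, and
$$\chi(g)=s\,\delta_{g,0},\qquad [f,f'](g)=s^{-1}\sum_hf(h)f'(g-h).$$
So $[\chi,\mathrm{id}]=[\mathrm{id},\chi]=\mathrm{id}$.

Let $\beta$ and $\theta$ act by nonzero scalars $b(g,h)$ and $t(g)$. The two hexagons say that $b$ is multiplicative in its first and in its second variable. The other relations of $\mathcal O$ say that $t(0)=1$ and
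$$t(g+h)=b(g,h)\,b(h,g)\,t(g)\,t(h),\qquad t(-g)=t(g),\qquad \sum_h\frac{t(h)}{t(g-h)}=|A|\,\delta_{g,0}, \tag{3}$$
$$\sum_ht(h)=s. \tag{4}$$

7.2. **Proof of the second part of Theorem 3.** Take $A=\mathbb F_2^3\times\mathbb F_2^3$, so that $s=8$, and put
$$t(x,y)=(-1)^{x\cdot y+x_1x_2x_3},\qquad b\big((x,y),(x',y')\big)=(-1)^{x\cdot y'+x_1x_2x_3'+x_1x_3x_2'+x_2x_3x_1'} .$$
The exponent of $t$ is one of Rothaus's cubic bent functions [17].

The first equation of (3) follows by expanding $(x_1+x_1')(x_2+x_2')(x_3+x_3')$, and the second is trivial. For the third, let $g=(x',y')$ and $h=(x,y)$. The sum over $y$ vanishes unless $x'=0$, and in that case the sum over $x$ vanishes unless $y'=0$. In (4), only $x=0$ survives the sum over $y$, and it contributes $8$.

The function $b$ is multiplicative in its second variable. It is not multiplicative in its first: if $e_i$ denotes the $i$th basis vector of the first factor, then
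$$b(e_1+e_2,e_3)=-1,\qquad b(e_1,e_3)=b(e_2,e_3)=1 .$$
Exchanging the arguments of $b$ preserves (3) and exchanges the two hexagons. So, whichever hexagon is listed, we obtain a representation of $\mathcal O$ in which the other fails. The two sides of the omitted hexagon are therefore distinct in $\mathbf F(\mathcal O)$, although they have the same realization. □

**Remark 20.** The comparison with $\mathcal F$ in [2, §§6–7] uses coherence for braided structures, and so should be read as a comparison with $\mathcal O^+$. With that reading, Theorem 3 also gives $\mathbf F(\mathcal F)\simeq\mathbf{Bord}$. We have not used that comparison.

7.3. **Proof of Theorem 2.**

*The bound $p\ge2$.* Every component of the realization of a tortile generator meets its target. Since $S^3$ must be realized, some new generator $G$ has a component $G_0$ disjoint from its target. The boundary of $G_0$ is then a union of closed components of the source.

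Suppose that $G$ is the only new generator, and consider a composite $\mathrm{id}_I\Rightarrow S$. If $G$ does not occur, the composite realizes $H_S$. Otherwise the first occurrence of $G$ is glued onto a handlebody $H_{S'}$. Each component of $H_{S'}$ has connected boundary, so $G_0$ becomes part of a closed component. Thus $S^2\times[0,1]$, regarded as a bordism from $\emptyset$, is never realized. This is a contradiction.

*The bound $q\ge p+1$.* By Theorem 1, we may identify $\mathbf F(\mathcal P)$ with $\mathbf F(\mathcal K)$, compatibly with $\mathcal T$. Let $G_1,\dots,G_p$ be the new generators. Let $a_{ji}$ be the number of occurrences of $G_i$ on the left of the $j$th new relation, minus the number on the right. We show that
$$p\le\operatorname{rank}(a_{ji})<q .$$

Suppose an example from Section 7.1 satisfies both hexagons and (3). Put $\xi=s^{-1}\sum_ht(h)$. If $\Lambda,\mu^\dagger,\nu^\dagger$ are multiplied by scalars $\ell_1,\ell_2,\ell_3$, the four relations of Definition 6 become
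$$\ell_2\ell_3=1,\qquad \ell_1\ell_2=1,\qquad \ell_1=\ell_2,\qquad \ell_1\xi=1. \tag{5}$$

First take $A=0$, so that $\xi=1$ and all 2-morphisms are scalars. If the rank is less than $p$, there is a point $z\neq(1,\dots,1)$ of $(\mathbb C^\times)^p$ with $\prod_iz_i^{a_{ji}}=1$ for all $j$. Then $G_i\mapsto z_i$ extends this tortile object to a representation of $\mathbf F(\mathcal K)$. But (5) forces $\ell_1=\ell_2=\ell_3=1$. So every 2-morphism is sent to $1$, contradicting the choice of $z$.

Next take $A=\mathbb Z/3$, with $b(g,h)=\exp(2\pi\mathrm i\,gh/3)$ and $t(g)=b(g,g)$. Both hexagons and (3) hold, and $\xi=\mathrm i$. So all the relations of $\mathcal K$ hold up to nonzero scalars. We obtain a functor from $\mathbf F(\mathcal K)$ to the quotient of $2\mathbf{Vect}$ in which proportional 2-morphisms are identified.

Lift the images of the $G_i$ to $2\mathbf{Vect}$. The $j$th relation then holds up to a nonzero scalar, and rescaling each $G_i$ by $z_i$ multiplies that scalar by $\prod_iz_i^{a_{ji}}$. If the rank is $q$, the resulting map $(\mathbb C^\times)^p\to(\mathbb C^\times)^q$ is surjective, so we can make all the relations hold exactly.

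This gives a representation of $\mathbf F(\mathcal K)$ with the same tortile object, in which $\Lambda,\mu^\dagger,\nu^\dagger$ have only been rescaled. But (5) implies $\xi^2=1$, whereas $\xi=\mathrm i$. Hence the rank is less than $q$. □
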